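\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\M}{M^{n+1}_{\kappa}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}

\title[Alexandrov Theorem and log-convex weights]{The Alexandrov Theorem holds for a radial weight if and only if the weight is log-convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Alexandrov Theorem for every smooth radial log-convex weight on Euclidean space, hyperbolic space and the hemisphere, which settles a conjecture of Johne and Silini. Conversely, in ambient dimension at least three we construct a counterexample for every other smooth radial weight.
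\end{abstract}

\maketitle

\section{Introduction}

A soap bubble is a critical point of area under a volume constraint, and so it has constant mean curvature. Must it be round? In 1956 A.~D.~Aleksandrov \cite{Aleksandrov} showed by a reflection argument that the answer is yes for closed embedded hypersurfaces, while the tori of H.~Wente \cite{Wente} show that it is no for immersed ones. Proofs of Alexandrov's Theorem by integral inequalities were found by R.~Reilly \cite{Reilly} and A.~Ros \cite{Ros}, and this approach led S.~Brendle \cite{Brendle} to an Alexandrov Theorem in warped products.

The same question arises when area and volume are both measured with a weight $\rho>0$. The critical points are then the hypersurfaces with constant weighted mean curvature
\[
H_\rho=H+\langle D\log\rho,\nu\rangle .
\]
We work in the space $\M$, which is the simply connected space form of curvature $\kappa$ with a base point $o$ if $\kappa\le0$, and the open hemisphere of curvature $\kappa$ centered at $o$ if $\kappa>0$. A \emph{radial weight} is a smooth function $\rho=\exp(\psi(r))$ on $\M$, where $r$ is the distance from $o$. It is \emph{log-convex} if $\psi''\ge0$.

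C.~Rosales, A.~Ca\~nete, V.~Bayle and F.~Morgan \cite{RCBM} showed that the centered spheres in $\R^{n+1}$ are all stable precisely when $\rho$ is log-convex. G.~Chambers \cite{Chambers} proved that they are then isoperimetric, and L.~Silini \cite{Silini} studied the hyperbolic version of this problem. These results leave open whether there are further critical points.

Recently F.~Johne and L.~Silini \cite{JS} obtained an Alexandrov Theorem for $n\ge2$, $\kappa\le0$ and radial weights which satisfy
\begin{equation}\label{eq:JS}
\psi'\ge0\quad\text{and}\quad
A_\kappa:=\Big(\psi''+\frac{(\psi')^2}{2}+(n+1)\frac{\cs_\kappa}{\sn_\kappa}\psi'+\kappa n\psi\Big)'\ge0 .
\end{equation}
Independently, J.~Bai and C.~Xia \cite{BX} proved such a theorem in warped products under a related third order condition; see also \cite{BX2}. Both proofs rest on a weighted Heintze--Karcher inequality, and both cover the expander weight $\exp(\alpha|x|^2)$, $\alpha>0$. In space forms both conditions imply log-convexity (see Appendix \ref{app}), but they exclude such log-convex examples as $\psi=\sqrt{1+r^2}$ for $\kappa=0$ and $\psi=\log\cosh r$ for $\kappa=-1$. Johne and Silini raised the conjecture that log-convexity alone is sufficient.

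Our first result confirms this conjecture. We put
\[
R_0=\sup\{R\ge0:\psi'=0\text{ on }[0,R]\}.
\]

\begin{theorem}[Alexandrov Theorem for log-convex weights]\label{thm:A} \ \\
Let $n\ge1$, $\kappa\in\R$, and let $\rho$ be a log-convex radial weight on $\M$. Suppose $\Sigma^n\subset\M$ is a closed, connected and embedded hypersurface with constant weighted mean curvature. Then $\Sigma$ is a geodesic sphere, and it is centered at $o$ or contained in $\{r\le R_0\}$.
\end{theorem}

All these spheres do have constant weighted mean curvature. The second alternative, which also appears in \cite{BX}, can occur only if $\rho$ is constant near $o$. Embeddedness is needed even for the expander weight, by examples of M.~Qi \cite{Qi}.

Our second result shows that the class of weights cannot be enlarged.

\begin{theorem}[Necessity of log-convexity]\label{thm:B} \ \\
Let $n\ge2$, $\kappa\in\R$, and let $\rho$ be a radial weight on $\M$ which is not log-convex. Then there is an embedded hypersurface with constant weighted mean curvature, diffeomorphic to $\Sphere^n$, which is neither a sphere centered at $o$ nor contained in $\{r\le R_0\}$.
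\end{theorem}

Thus, for $n\ge2$, \emph{the conclusion of Theorem \ref{thm:A} holds for a radial weight if and only if the weight is log-convex}. For the Gaussian weight non-round embedded examples were known before, see for instance the work of Q.-M.~Cheng, J.~Lai and G.~Wei \cite{CLW}.

The proof of Theorem \ref{thm:A} also gives a stability estimate. It is independent of the dimension and requires no a priori bound on the geometry of $\Sigma$.

\begin{theorem}[Stability for uniformly log-convex weights]\label{thm:C} \ \\
Let $n\ge1$ and let $\rho$ be a radial weight on $\R^{n+1}$ with $\psi''\ge m>0$. Suppose $\Sigma^n$ is a closed, connected and embedded hypersurface with $|H_\rho(x)-H_\rho(y)|\le L|x-y|$ for all $x,y\in\Sigma$. Then
\[
1-\frac{\min_\Sigma r}{\max_\Sigma r}\le\frac{2L}{m}.
\]
The constant $2$ is optimal.
\end{theorem}

We do not use a Heintze--Karcher inequality, and we make no claim about general warped products. Our argument is a reflection argument, although the reflections involved do not preserve the weight. In Euclidean space we maximize the two-point function
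\[
Z(x,y)=\frac{|x|^2-|y|^2}{2|x-y|},\qquad x,y\in\Sigma,
\]
which is the signed distance from the origin to the hyperplane bisecting $x$ and $y$. At a maximizing pair the reflected hypersurface touches $\Sigma$ from the inside, so $H(x)\ge H(y)$. Since the direction of the hyperplane has been optimized as well, there is an additional first order condition: \emph{the normal lines at $x$ and at $y$ have the same distance from the origin}. As $|x|>|y|$, the normal is closer to the radial direction at $x$ than at $y$. The monotonicity of $\psi'$ now shows that $\langle D\log\rho,\nu\rangle$ is also at least as large at $x$ as at $y$.

The reflection method is due to Aleksandrov. Reflections in all hyperplanes which avoid a fixed ball have been used for geometric flows by B.~Chow and R.~Gulliver \cite{CG} and by W.~Feldman and I.~Kim \cite{FK}. For the use of two-point functions in geometry we refer to the survey \cite{Brendle2}. A comparison of the weight term at pairs of points on a generating curve is also central to the proof of Chambers \cite{Chambers}.

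Section 2 fixes notation and records two formulas in space forms. In Section 3 we study the maxima of the two-point function; the weight plays no role there. Theorems \ref{thm:A} and \ref{thm:C} are proved in Section 4, and Theorem \ref{thm:B} in Section 5. The appendix compares our hypothesis with the earlier ones.

\section{Preliminaries}

Let $\sn=\sn_\kappa$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and put $\cs=\cs_\kappa=\sn'$ and $\ct=\cs/\sn$. The function $r$ takes values in $[0,\bar r)$, where $\bar r=\infty$ for $\kappa\le0$ and $\bar r=\pi/(2\sqrt\kappa)$ for $\kappa>0$. On $(0,\bar r)$ the function $\cs$ is positive, and $\ct$ is strictly decreasing and strictly convex. A radial weight satisfies $\psi'(0)=0$, so in the log-convex case $\psi'$ is nonnegative and nondecreasing.

We write $d$ for the distance and $D$ for the Levi-Civita connection of $\M$, and define
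\[
\Phi=\int_0^r\sn,\qquad X=D\Phi=\sn(r)\,\partial_r .
\]
Then $D^2\Phi=\cs(r)\langle\cdot,\cdot\rangle$ and $\cs(r)=1-\kappa\Phi$.

All hypersurfaces are smooth. A closed, connected and embedded hypersurface $\Sigma$ bounds a relatively compact open set $\Omega\subset\M$. We denote the outward unit normal by $\nu$, the second fundamental form by $h(V,W)=\langle D_V\nu,W\rangle$, and its trace by $H$. The tangential part of a vector $V$ is $V^\parallel$. We put
\[
u=\langle X,\nu\rangle,\qquad q=\langle D\log\rho,\nu\rangle,
\]
so that $H_\rho=H+q$. Away from $o$ let $\theta\in[0,\pi]$ be the angle between $\nu$ and $\partial_r$. Then
\[
u=\sn(r)\cos\theta,\qquad |X^\parallel|=\sn(r)\sin\theta,\qquad q=\psi'(r)\cos\theta .
\]

For distinct $x,y\in\M$ we define the two-point function
\[
Z(x,y)=\frac{\Phi(x)-\Phi(y)}{2\sn(d(x,y)/2)} .
\]

\begin{lemma}[Midpoint formula]\label{lem:mid} \ \\
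Let $\gamma$ be a unit speed geodesic in $\M$ and $\varphi=\Phi\circ\gamma$. Then $\varphi'=\langle X,\gamma'\rangle$ is strictly increasing, and
\[
Z(\gamma(s_1),\gamma(s_2))=\varphi'\Big(\frac{s_1+s_2}{2}\Big)\qquad\text{for }s_1>s_2 .
\]
\end{lemma}

\begin{proof}
We have $\varphi''=1-\kappa\varphi=\cs(r)>0$. For fixed $s_0$ the function $w(s)=\varphi(s_0+s)-\varphi(s_0-s)$ solves $w''+\kappa w=0$ with $w(0)=0$. Hence $w(s)=2\varphi'(s_0)\sn(s)$.
\end{proof}

By a \emph{hyperplane} we mean a complete totally geodesic hypersurface $P$ which meets $\M$ and does not contain $o$. For $\kappa>0$ hyperplanes and reflections are taken in the full sphere. Given $P$, let $p\in P$ be the point closest to $o$, let $t=r(p)\in(0,\bar r)$, and let $r_p=d(p,\cdot)$. Let $s$ be the signed distance from $P$ with $s(o)<0$, and let $P^+=\{x\in\M:s(x)>0\}$. The reflection in $P$ is denoted by $x\mapsto x^*$. The law of cosines reads
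\begin{equation}\label{eq:cos}
\Phi=\Phi(p)+\cs(t)\int_0^{r_p}\sn\;+\;\sn(t)\sn(s),
\end{equation}
and differentiation gives
\begin{equation}\label{eq:X}
X=\cs(t)\sn(r_p)\,Dr_p+\sn(t)\cs(s)\,Ds .
\end{equation}
In particular $\langle X,Ds\rangle=\sn(t)$ on $P$.

\begin{lemma}[Mirror pairs]\label{lem:mirror} \ \\
Let $P$ be a hyperplane and $x\in P^+$. Then $r(x^*)<r(x)$ and $Z(x,x^*)=\sn(t)$. The function $\langle Dr_p,Ds\rangle$ is positive at $x$ and negative at $x^*$. Moreover, the two partial gradients of
\[
G(x,y)=\Phi(x)-\Phi(y)-2\sn(t)\sn(d(x,y)/2)
\]
at the pair $(x,x^*)$ are
\begin{equation}\label{eq:DG}
D_1G=\cs(t)\,(\sn(r_p)Dr_p)(x),\qquad D_2G=-\cs(t)\,(\sn(r_p)Dr_p)(x^*).
\end{equation}
\end{lemma}

\begin{proof}
The reflection preserves $r_p$ and changes the sign of $s$, and $d(x,x^*)=2s(x)$. So the first two claims follow from \eqref{eq:cos}. Let $\gamma$ be the geodesic through $x^*$ and $x$, parametrized by $s$. Solving $\varphi'''+\kappa\varphi'=0$ we find
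\[
\langle X,Ds\rangle=\sn(t)\cs(s)+\cs(r(\gamma(0)))\sn(s)
\]
along $\gamma$. By \eqref{eq:X} the function $\langle Dr_p,Ds\rangle$ therefore has the sign of $s$. Finally, at $(x,x^*)$ we have $D_1d=Ds(x)$ and $D_2d=-Ds(x^*)$, so \eqref{eq:DG} follows from \eqref{eq:X}.
\end{proof}

\section{Geometric observations for the two-point function}

In this section $\Sigma=\partial\Omega$ is any closed, connected and embedded hypersurface which is not a sphere centered at $o$. Then $r$ is not constant on $\Sigma$, so
\[
\mu=\sup\{Z(x,y):x,y\in\Sigma,\ x\ne y\}
\]
is positive. It is finite by Lemma \ref{lem:mid}. We call a hyperplane $P$ \emph{critical} if $\sn(t)=\mu$. In that case $G\le0$ on $\Sigma\times\Sigma$. A \emph{contact point} of a critical hyperplane is a point $x\in\Sigma\cap P^+$ with $x^*\in\Sigma$.

\begin{lemma}[Reflection property]\label{lem:refl} \ \\
If $P$ is critical, then $\Omega\cap P^+\subset\Omega^*$.
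\end{lemma}

\begin{proof}
Let $\gamma$ be a maximal geodesic of $\M$ which meets $P$ orthogonally, parametrized by $s$. Since $(\Phi\circ\gamma)'(0)=\mu$, Lemma \ref{lem:mid} shows that
\begin{equation}\label{eq:line}
\gamma(s_1),\gamma(s_2)\in\Sigma\ \text{ and }\ s_1\neq s_2\quad\Longrightarrow\quad s_1+s_2\le0 .
\end{equation}
Suppose $\gamma(s_0)\in\Omega$ with $s_0>0$. As $\gamma$ eventually leaves $\overline\Omega$, there is $s_1>s_0$ with $\gamma(s_1)\in\Sigma$. By \eqref{eq:line} the segment $\gamma([-s_0,s_0])$ misses $\Sigma$. Hence $\gamma(-s_0)\in\Omega$.
\end{proof}

The next lemma contains the additional first order condition.

\begin{lemma}[Normals at contact points]\label{lem:contact} \ \\
Let $x$ be a contact point of a critical hyperplane. Then $\nu=Dr_p$ both at $x$ and at $x^*$. Moreover,
\[
|X^\parallel(x)|=|X^\parallel(x^*)|\qquad\text{and}\qquad u(x)>0 .
\]
\end{lemma}

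\begin{proof}
The restriction of $G$ to $\Sigma\times\Sigma$ has a maximum at $(x,x^*)$. By \eqref{eq:DG} we get $\nu=\pm Dr_p$ at both points. By Lemma \ref{lem:mirror} the geodesic $\gamma$ through $x^*=\gamma(-s_0)$ and $x=\gamma(s_0)$ is thus transversal to $\Sigma$ at both points. By \eqref{eq:line}, $x$ is the only point of $\Sigma$ on $\gamma$ with parameter greater than $-s_0$. Consequently $\gamma$ lies outside $\Omega$ for $s>s_0$, and by transversality it lies inside $\Omega$ for $|s|<s_0$. So $\langle\nu,Ds\rangle$ is positive at $x$ and negative at $x^*$, and both signs are plus.

Now \eqref{eq:X} gives $X^\parallel=\mu\cs(s)(Ds)^\parallel$ at both points. The reflection maps $\nu(x)$ to $\nu(x^*)$ and $Ds(x)$ to $-Ds(x^*)$, so the two lengths agree. Finally, $u=\cs(t)\sn(r_p)+\mu\cs(s)\langle Ds,\nu\rangle>0$ at $x$.
\end{proof}

\begin{proposition}[Existence of a touching point]\label{prop:touch} \ \\
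There are a critical hyperplane $P$ and a point $x\in\Sigma$ such that one of the following holds:
\begin{enumerate}
\item[(a)] $x$ is a contact point of $P$.
\item[(b)] $x\in P$, $X^\parallel(x)=\mu\,Ds(x)$, $u(x)>0$, and $|X^\parallel|$ attains its maximum over $\Sigma$ at $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $Z(x,y)=\mu$ for two distinct points of $\Sigma$. Then $r(x)>r(y)$, so their bisector is a hyperplane $P$ with $x\in P^+$ and $x^*=y$. It is critical by Lemma \ref{lem:mirror}, and (a) holds.

Otherwise some maximizing sequence $(x_j,y_j)$ converges to a pair $(x,x)$. After passing to a subsequence, the directions of the segments from $y_j$ to $x_j$ converge to a unit vector $e\in T_x\Sigma$, and Lemma \ref{lem:mid} gives $\langle X(x),e\rangle=\mu$. Every unit tangent vector of $\Sigma$ is a limit of directions of chords, so the same lemma gives $|X^\parallel|\le\mu$ on $\Sigma$. Hence $X^\parallel(x)=\mu e$, and $|X^\parallel|$ is maximal at $x$. Let $P$ be the totally geodesic hypersurface through $x$ orthogonal to $e$. Since $\langle X(x),e\rangle=\mu>0$, we have $o\notin P$, $Ds(x)=e$ and $\sn(t)=\mu$.

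It remains to determine the sign of $u(x)$. The Hessian of $\Phi|_\Sigma$ is $\cs(r)\langle\cdot,\cdot\rangle-uh$. As $x$ is a critical point of $|X^\parallel|^2$, we obtain
\begin{equation}\label{eq:principal}
u\,h(e,\cdot)=\cs(r)\langle e,\cdot\rangle\qquad\text{on }T_x\Sigma .
\end{equation}
Thus $u(x)\ne0$. Every point $x'$ beyond $x$ on the ray from $o$ through $x$ satisfies $Z(x',x)>|X(x)|\ge\mu$ by Lemma \ref{lem:mid}. So this part of the ray misses $\Sigma$, and hence it lies outside $\Omega$. Therefore $u(x)>0$.
\end{proof}

We now introduce coordinates near any point $x$ as in (a) or (b). In both cases $\Sigma=\partial\Omega$ and $\Sigma^*=\partial\Omega^*$ pass through $x$ with the same outward normal. Choose normal coordinates $(z,w)\in\R^n\times\R$ centered at $x$ with $\partial_w=\nu(x)$. In case (b) we also require $\partial_{z_1}=Ds(x)$, so that the reflection is $z_1\mapsto-z_1$. Near $x$ we have
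\[
\Omega=\{w<f(z)\},\qquad\Omega^*=\{w<\tilde f(z)\},
\]
where $f$, $\tilde f$ and their gradients vanish at $0$. For small $\epsilon>0$ let
\[
U=\{|z|<\epsilon\}\ \text{ in case (a)},\qquad U=\{|z|<\epsilon,\ z_1>0\}\ \text{ in case (b)}.
\]
Lemma \ref{lem:refl} implies
\begin{equation}\label{eq:order}
v:=\tilde f-f\ge0\quad\text{in }U.
\end{equation}
We consider the two points of $\Sigma$ given by
\[
x(z)=(z,f(z)),\qquad y(z)=(z,\tilde f(z))^* .
\]
In case (b) we have $y(z)=x(-z_1,z_2,\dots,z_n)$. Since the reflection is an isometry,
\[
H(x(z))=\mathcal M[f](z),\qquad H(y(z))=\mathcal M[\tilde f](z),
\]
where $\mathcal M[f]=-a^{ij}(z,f,Df)f_{ij}+b(z,f,Df)$ is the mean curvature operator for graphs. Its coefficients are smooth, and $(a^{ij})$ is positive definite. At the center of the normal coordinates this gives
\begin{equation}\label{eq:trace}
H(x)-H(x^*)=\Delta v(0).
\end{equation}

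\section{Alexandrov Theorem for log-convex weights}

We keep the notation of Section 3. The weight enters through the following comparison. If $\psi''>0$, the last part of its proof is not needed.

\begin{proposition}[Comparison of the weight terms]\label{prop:weight} \ \\
Suppose $\rho$ is log-convex and $H_\rho$ is constant. Let $P$ be critical and let $x$ be as in (a) or (b). If $\epsilon$ is small, then
\[
q(x(z))\ge q(y(z))\qquad\text{for all }z\in U .
\]
In case (a), if $\psi'(r(x))>0$ and $\theta(x)\ne0$, then $q(x)>q(x^*)$.
\end{proposition}

\begin{proof}
In case (b) we regard $r$ and $\theta$ as functions of $z$ by means of $x(z)$. At $z=0$ we have $\partial_1r=\mu/\sn(r)>0$, $|X^\parallel|=\mu$ and $\partial_1|X^\parallel|=0$, hence $\partial_1\sin\theta<0$. As $\cos\theta>0$, it follows that $\partial_1\cos\theta>0$. So near $0$ both $\psi'(r)$ and $\cos\theta$ are nonnegative and nondecreasing in $z_1$. The same holds for their product $q$, which is the claim.

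In case (a) put $y=x^*$, $r_x=r(x)$ and $r_y=r(y)$. Recall that $r_x>r_y$ and $\cos\theta(x)>0$. If $\psi'(r_x)=0$, then $q=0$ near $y$ and $q\ge0$ near $x$, and we are done. If $q(x)>q(y)$, we are done by continuity. So assume that $q(y)\ge q(x)>0$. Then $y\ne o$, and the monotonicity of $\psi'$ gives $\theta(y)\le\theta(x)<\pi/2$. On the other hand, Lemma \ref{lem:contact} states that
\[
\sn(r_x)\sin\theta(x)=\sn(r_y)\sin\theta(y).
\]
This forces $\theta(x)=\theta(y)=0$. In particular, the last assertion of the proposition holds.

It remains to treat this degenerate configuration. Since $X^\parallel=\mu\cs(s)(Ds)^\parallel$ vanishes at both points, we have $\partial_r=\nu=Ds$ at $x$ and $\partial_r=\nu=-Ds$ at $y$. Thus the segment from $y$ to $x$ passes through $o$, its midpoint is $p$, and
\[
a:=r_p(x)=\tfrac12(r_x+r_y).
\]
Moreover $q(x)=\psi'(r_x)\ge\psi'(r_y)=q(y)$. Hence $q(x)=q(y)$ and $H(x)=H(y)$. By \eqref{eq:order} and \eqref{eq:trace} the Hessian of $v$ at $0$ is nonnegative and trace-free, so $v=O(|z|^3)$.

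The function $g(z,\zeta)=G(x(z),y(\zeta))$ is nonpositive and vanishes at $(0,0)$. Since $G(x(z),x(z)^*)=0$ and $d(y(z),x(z)^*)=O(|z|^3)$, we have $g(z,z)=O(|z|^3)$. The Hessian of $g$ at $(0,0)$ is semidefinite, so all vectors $(z,z)$ belong to its kernel. Therefore $Dg(z,z)=O(|z|^2)$. By \eqref{eq:DG} this yields $(Dr_p)^\parallel=O(|z|^2)$, that is $\nu=Dr_p+O(|z|^2)$, at $x(z)$. It follows that $h=\ct(a)\langle\cdot,\cdot\rangle$ at $x$. As $v=O(|z|^3)$, the same is true at $y$.

The function $r|_\Sigma$ has critical points at $x$ and $y$ with Hessian $(\ct(r)-\ct(a))\langle\cdot,\cdot\rangle$, and the length of its gradient is $\sin\theta$. Hence
\begin{align*}
\sin\theta(x(z))&=(\ct(a)-\ct(r_x))\,|z|+O(|z|^2),\\
\sin\theta(y(z))&=(\ct(r_y)-\ct(a))\,|z|+O(|z|^2).
\end{align*}
By the strict convexity of $\ct$ the first coefficient is smaller than the second. Thus $\cos\theta(x(z))\ge\cos\theta(y(z))>0$ for small $z$. Since also $r(x(z))>r(y(z))$, the claim follows.
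\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}] \ \\
Suppose that $\Sigma$ is not a sphere centered at $o$. Let $P$ be the hyperplane from Proposition \ref{prop:touch}, and let $x$ be any point satisfying (a) or (b) for $P$. Since $H+q$ is constant, Proposition \ref{prop:weight} gives $\mathcal M[f]\le\mathcal M[\tilde f]$ in $U$. So $v\ge0$ satisfies a uniformly elliptic inequality
\[
\tilde a^{ij}v_{ij}+\tilde b^iv_i+\tilde c\,v\le0\quad\text{in }U
\]
with bounded coefficients, and we may replace $\tilde c$ by $\min\{\tilde c,0\}$. We have $v(0)=0$ and $Dv(0)=0$. The strong maximum principle in case (a), and Hopf's boundary point lemma in case (b), imply that $v=0$ in $U$; see \cite[Lemma 3.4 and Theorem 3.5]{GT}.

It follows that the set $S$ of contact points of $P$ is nonempty and open in $\Sigma\cap P^+$. It is clearly closed in $\Sigma\cap P^+$. By Lemma \ref{lem:contact} the function $r_p$ is equal to a constant $a$ on a component of $S$. This component is then open and closed in the half-sphere $\{r_p=a,\ s>0\}$, and so it coincides with it. Hence $\Sigma$ contains the closure of this half-sphere and its mirror image. Since $\Sigma$ is connected, $\Sigma=\{r_p=a\}$.

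Now $H$ is constant, and so is $q$. By the last assertion of Proposition \ref{prop:weight} we have $\psi'(r)=0$ at all points of the half-sphere where $\theta\ne0$. By \eqref{eq:X} this excludes only the point where $r=t+a$. By continuity $\psi'(t+a)=0$, and therefore $\max_\Sigma r=t+a\le R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}] \ \\
Let $r_-$ and $r_+$ be the minimum and the maximum of $r$ on $\Sigma$. We may assume $r_-<r_+$. Evaluating $Z$ at points where they are attained gives $\mu\ge(r_+-r_-)/2$. So it suffices to prove that $L\ge m\mu/r_+$.

We have $q=Q(|X^\parallel|,u)$, where $Q(b,u)=\partial_u\big[\psi(\sqrt{b^2+u^2})\big]$. The eigenvalues $\psi''$ and $\psi'/r$ of $D^2\log\rho$ are at least $m$, and hence $\partial_uQ\ge m$. We apply Proposition \ref{prop:touch}.

In case (a) put $y=x^*$ and $a=|x-p|$. By Lemma \ref{lem:contact} we have $a\le u(x)\le r_+$ and
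\[
u(x)-u(y)=\frac{\langle p,x-y\rangle}{a}=\frac{\mu|x-y|}{a},
\]
and $|X^\parallel|$ has the same value at both points. Moreover $H(x)\ge H(y)$ by \eqref{eq:order} and \eqref{eq:trace}. Thus $H_\rho(x)-H_\rho(y)\ge m\mu|x-y|/r_+$.

In case (b), equation \eqref{eq:principal} gives $f_{1j}(0)=0$ for $j\ge2$. Hence
\[
0\le v(z)=-\tfrac13f_{111}(0)z_1^3-z_1\sum_{j,k\ge2}f_{1jk}(0)z_jz_k+O(|z|^4)\qquad\text{in }U.
\]
It follows that $f_{1ii}(0)\le0$ for every $i$, and so $\partial_1H=-\sum_if_{1ii}\ge0$ at $x$. At this point we also have $\partial_1|X^\parallel|=0$ and, by \eqref{eq:principal}, $\partial_1u=h(\partial_1,X^\parallel)=\mu/u$. Therefore $L\ge\partial_1H_\rho\ge m\mu/u\ge m\mu/r_+$.

For optimality take $\psi=mr^2/2$ and a unit sphere with center $p$, where $0<|p|<1$. Then $H_\rho=n+m+m\langle p,x-p\rangle$, so $L=m|p|$, while $1-r_-/r_+=2|p|/(1+|p|)$. Now let $p\to0$.
\end{proof}

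\section{Counterexamples for all other weights}

If $\rho$ is not log-convex, then either $\psi''$ takes both signs, or $\psi$ is concave and not constant. Theorem \ref{thm:B} therefore follows from the next two propositions. The first is a standard Lyapunov--Schmidt argument.

\begin{proposition}[Bifurcation from centered spheres] \ \\
The conclusion of Theorem \ref{thm:B} holds if $\psi''$ takes both signs.
\end{proposition}

\begin{proof}
By continuity there is an interval $[r_1,r_2]\subset(0,\bar r)$ with $\psi''(r_1)\psi''(r_2)<0$ on which $\sn^2\psi''\ge-1$. Note that $r_1>R_0$. We consider functions on $\Sphere^n$ which depend only on the first coordinate $\omega_1$. Let $\mathcal H(w)$ be the weighted mean curvature of the radial graph $r=w(\omega)$. This defines a smooth map from an open subset of $C^{2,1/2}$ to $C^{0,1/2}$. Its linearization at a constant $R$ is
\[
\mathcal L_R=-\frac{\Delta_{\Sphere^n}+n}{\sn^2(R)}+\psi''(R).
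\]
Let $\Pi$ be the $L^2$-projection onto the orthogonal complement of $1$ and $\omega_1$. On the range of $\Pi$ the eigenvalues of $-\Delta_{\Sphere^n}-n$ are at least $n+2$, so $\mathcal L_R$ is invertible there for all $R\in[r_1,r_2]$. For these $R$ and small $|\tau|$ the implicit function theorem gives a smooth family $w_{R,\tau}$ in the range of $\Pi$ with $w_{R,0}=0$ and
\[
\mathcal H(R+\tau\omega_1+w_{R,\tau})=\lambda(R,\tau)+b(R,\tau)\,\omega_1,
\]
where $\lambda$ and $b$ are real-valued. Differentiating at $\tau=0$ we get $b(R,\tau)=\tau\psi''(R)+O(\tau^2)$. For small fixed $\tau>0$ the function $b(\cdot,\tau)$ therefore has a zero in $[r_1,r_2]$. The corresponding graph has constant weighted mean curvature, and it is smooth by elliptic regularity. On this graph $r$ is nonconstant and greater than $R_0$.
\end{proof}

In the concave case we construct two almost round spheres joined by a thin neck around $o$. We use a shooting argument and follow the first integral of the Delaunay equation along the solution. A similar perturbation of a semicircle is used in \cite{Qi} for the expander weight, where it leads to immersed examples.

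\begin{proposition}[Dumbbells for log-concave weights] \ \\
The conclusion of Theorem \ref{thm:B} holds if $\psi''\le0$ and $\psi$ is not constant.
\end{proposition}

\begin{proof}
Here $R_0<\bar r$. For $R\ge R_0$ close to $R_0$ we work in the space of curvature $\kappa R^2$ with the weight $\exp(\psi(Rr))$. For $R>0$ this is a rescaling of the given weighted space. In this proof $\sn$, $\cs$ and $\ct$ refer to the curvature $\kappa R^2$. The function
\[
k_R(r)=-R\,\psi'(Rr)
\]
is nonnegative and nondecreasing, and $q=-k_R(r)\cos\theta$. We have $k_{R_0}=0$ on $[0,1]$, and $k_R(1)>0$ for $R>R_0$.

In Fermi coordinates around a geodesic through $o=(0,0)$ the metric is
\[
\cs^2(\eta)\,d\xi^2+d\eta^2+\sn^2(\eta)\,g_{\Sphere^{n-1}} .
\]
In these coordinates the metric and the weight depend smoothly on $R\ge R_0$, also if $R_0=0$. Put $J(\eta)=\sn^{n-1}(\eta)\cs(\eta)$. A curve with arclength parameter $\tau$ generates a hypersurface of revolution with $H_\rho=\lambda$ if
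\begin{equation}\label{eq:ode}
\xi'=-\frac{\sin\alpha}{\cs(\eta)},\qquad\eta'=\cos\alpha,\qquad
\alpha'=\lambda-q-\frac{\partial_\eta J}{J}\sin\alpha,
\end{equation}
where $\nu=\cos\alpha\,\partial_\xi/\cs(\eta)+\sin\alpha\,\partial_\eta$. For $a$ close to $1/2$ we take $\lambda=n\ct(a)$, and we let $\gamma_{a,R}$ be the solution starting at $(\xi,\eta,\alpha)=(1,0,0)$. Near the axis, with $\eta$ as the variable, it is obtained by the contraction principle from
\[
\sin\alpha=\frac1J\int_0^\eta J\,(\lambda-q),\qquad\xi=1-\int_0^\eta\frac{\tan\alpha}{\cs}.
\]
These equations show that the hypersurface is of class $C^2$, hence smooth, at the axis. Together with \eqref{eq:ode} they also show that the curve depends continuously in $C^2$ on $(a,R)$, on every compact time interval on which it does not return to the axis. The curve $\gamma_{a,R_0}$ is the semicircle of radius $a$ from $(1,0)$ to $(1-2a,0)$.

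Along $\gamma_{a,R}$ we define
\[
F=J\sin\alpha-\frac\lambda n\sn^n(\eta),\qquad I(\tau)=\int_0^\tau\cos\theta\,\Big(\frac{\sn^n(\eta)}{n}\Big)' .
\]
By \eqref{eq:ode} we have $F(0)=0$ and
\begin{equation}\label{eq:F}
F'=-qJ\cos\alpha=k_R(r)\,I' .
\end{equation}

\emph{Step 1: Positivity of $F$ before the neck.} The semicircle $\gamma_{1/2,R_0}$ arrives at $o$ at some time $T$. On it $r''(0)<0$, and on $(0,T)$ we have $r'<0$, while $\cos\theta=\ct(1/2)/\ct(r/2)$ is positive and strictly decreasing. Integration by parts shows that $I>0$ on $(0,T]$ for this curve. Fix $\tau_1\in(0,T)$ with $r(\tau_1)>1/2$, and $c>0$ with $I>c$ on $[\tau_1,T]$.

Let $0<\delta<T-\tau_1$ be a small number, to be fixed in Step 2, and put $\tau_2=T-\delta$. By continuous dependence there is $\epsilon>0$ such that for $|a-1/2|\le\epsilon$ and $R_0\le R\le R_0+\epsilon$ the curve $\gamma_{a,R}$ satisfies
\begin{gather*}
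\xi>0,\quad\eta>0,\quad r'<0,\quad I>0\quad\text{on }(0,\tau_2],\\
I>c\ \text{ on }[\tau_1,\tau_2],\qquad r(\tau_1)>\tfrac12,\qquad\xi(\tau_2)<\delta,\qquad\eta(\tau_2)<\delta .
\end{gather*}
Near $\tau=0$ we use here that $r''<0$, $\cos\theta>0$ and $\cos\alpha>0$. Now let $R>R_0$. The function $k(\tau)=k_R(r(\tau))$ is nonnegative and nonincreasing on $[0,\tau_2]$, and $k(0)>0$. By \eqref{eq:F},
\[
F(\tau)=k(\tau)I(\tau)+\int_0^\tau(-k')\,I .
\]
Hence
\begin{equation}\label{eq:Fpos}
F>0\ \text{ on }(0,\tau_2],\qquad F(\tau_2)\ge c\,k(\tau_1)\ge c\,k_R(1/2).
\end{equation}
In particular $0<\alpha<\pi$ and $\xi'<0$ on $(0,\tau_2]$.

\emph{Step 2: Passage through the neck.} Below, $C$ denotes constants independent of $\delta$, $a$ and $R$. We continue the curve beyond $\tau_2$ as long as $\xi>0$, $\eta<1/4$ and $F>F(\tau_2)/2$. By the definition of $F$, on this arc $\eta$ and $\sin\alpha$ are bounded away from zero, and $\sin\alpha\ge\eta/C$. So the arc has finite length, and we may use $\xi\in(0,\delta)$ as its parameter. Since $r\le\xi+\eta<1/2$ and $n\ge2$, equations \eqref{eq:ode}, \eqref{eq:F} and \eqref{eq:Fpos} give
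\[
\Big|\frac{d\eta^2}{d\xi}\Big|\le C,\qquad
\Big|\frac{dF}{d\xi}\Big|\le C\,k_R(1/2)\,\eta^{n-2}\le C\,F(\tau_2).
\]
Thus $\eta^2\le C\delta$ and $F\ge(1-C\delta)F(\tau_2)$. If $\delta$ is small, the arc can therefore end only by reaching $\{\xi=0\}$, and it does so transversally. We fix $\delta$ so small that, in addition, the last equation in \eqref{eq:ode} implies
\begin{equation}\label{eq:turn}
\alpha'\le-\frac1{4\eta}\qquad\text{on this arc whenever }\sin\alpha\ge\tfrac12 .
\end{equation}
Let $\bar\alpha(a,R)\in(0,\pi)$ be the value of $\alpha$ at $\xi=0$. By transversality it is continuous in $a$.

\emph{Step 3: Closing the curve.} For $a=1/2+\epsilon$ the semicircle $\gamma_{a,R_0}$ crosses $\{\xi=0\}$ away from the axis with $\eta'<0$. Hence $\bar\alpha(1/2+\epsilon,R)>\pi/2$ for $R$ close to $R_0$.

For $a=1/2-\epsilon$ the semicircle returns to the axis at $\xi=2\epsilon$, after time $\tau_2$. So for $R$ close to $R_0$ the curve $\gamma_{a,R}$ passes, after time $\tau_2$, through a point with $\xi>2\epsilon$ and $\eta<\epsilon/100$. Suppose that $\bar\alpha\ge\pi/2$. By \eqref{eq:turn} the angle can cross $\pi/2$ only downwards, so $\alpha\ge\pi/2$ from time $\tau_2$ on. Then $\eta$ is nonincreasing, and $\eta<\epsilon/100$ for $0\le\xi\le2\epsilon$. The two arcs over $[\epsilon,2\epsilon]$ and $[0,\epsilon]$ have length at least $\epsilon/2$ each. On the first one there is a point with $\alpha\le5\pi/6$, since otherwise $\eta$ would drop by more than $\epsilon/4$. From this point on, \eqref{eq:turn} keeps $\alpha$ in $[\pi/2,5\pi/6]$ and gives $\alpha'\le-25/\epsilon$. This is impossible along the whole second arc. Hence $\bar\alpha(1/2-\epsilon,R)<\pi/2$.

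We fix such an $R>R_0$ and choose $a$ with $\bar\alpha(a,R)=\pi/2$. The reflection $\xi\mapsto-\xi$ preserves the metric and the weight, so by uniqueness for \eqref{eq:ode} the curve continues as its own mirror image. The full curve is a graph over $-1\le\xi\le1$ which meets the axis only at its endpoints. It generates a smooth embedded sphere with constant weighted mean curvature. After scaling back, this hypersurface contains a point with $r=R>R_0$ and a point with $r<R/4$.
\end{proof}

\appendix

\section{Comparison with the earlier conditions}\label{app}

We check that Theorem \ref{thm:A} covers the weights on space forms treated in \cite{JS} and \cite{BX}. For $\kappa=0$ the following fact is proved in \cite[Appendix B]{JS} by a different argument.

\begin{lemma}[The third order condition implies log-convexity] \ \\
If a radial weight on $\M$ satisfies \eqref{eq:JS}, then it is log-convex.
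\end{lemma}

\begin{proof}
Expanding the derivative in \eqref{eq:JS}, and using $\ct'=-1/\sn^2$ and $\cs^2+\kappa\sn^2=1$, we obtain
\[
\big(\sn^{n+1}e^\psi\psi''\big)'=\sn^{n+1}e^\psi\Big(A_\kappa+\frac{1+n\cs^2}{\sn^2}\,\psi'\Big)\ge0 .
\]
The function $\sn^{n+1}e^\psi\psi''$ vanishes at $0$, and hence $\psi''\ge0$.
\end{proof}

In a space form the conditions (C3) and (C4) of \cite{BX} become $\psi'\ge0$ and $A_\kappa\ge\ct\cdot(\psi')^2$. So they imply \eqref{eq:JS}, and the lemma applies to them as well.

\end{document}
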